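\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\IR}{IR}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ind}{\stackrel{\mathrm{ind}}{\longrightarrow}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Induced versus Ordinary Ramsey Numbers\\ of an Arbitrary Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R(H)$ be the Ramsey number of a graph $H$, and let $\IR(H)$ be the least order of a graph in which every red/blue edge-coloring produces a monochromatic induced copy of $H$.

We prove that, uniformly over all graphs $H$,
$$\log \IR(H)=\big(\log R(H)\big)^{1+o(1)}.$$
The best earlier general estimate had exponent $2+o(1)$. More precisely, every $d$-degenerate graph on $n$ vertices satisfies $\IR(H)\leq (2^dn)^{d^{o(1)}}$. For the hypercube we obtain the polynomial bound $\IR(Q_d)\leq 2^{O(d)}$. In the other direction, some $2$-degenerate graphs have induced Ramsey number $\Omega(n\log n)$.
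\end{abstract}

\section{Introduction}

For graphs $F$, $H$ and $G$, the notation $F\ind (H,G)$ means that every red/blue coloring of $E(F)$ produces an induced copy of $H$ with only red edges or an induced copy of $G$ with only blue edges. The {\it induced Ramsey number} $\IR(H,G)$ is the least order of such a graph $F$. It is finite by the work of Deuber \cite{D}, Erd\H{o}s, Hajnal and P\'osa \cite{EHP}, and R\"odl \cite{Ro}. We put $\IR(H)=\IR(H,H)$ and write $R(H)$ for the ordinary Ramsey number, so that $R(H)\leq \IR(H)$. Throughout, $\log$ denotes the binary logarithm.

Much of the subject concerns how far apart the two numbers can be. Axenovich and Gorgol \cite{AG} studied a fixed graph versus a large star, where both are linear in the size of the star. At the other extreme, Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM} proved Erd\H{o}s's conjecture that $\IR(H)\leq 2^{O(n)}$ for all graphs on $n$ vertices. The off-diagonal conjecture of Kohayakawa, Pr\"omel and R\"odl \cite{KPR} was then settled in \cite{ZKM,ACFK}, and Nenadov \cite{N} found the optimal form of the off-diagonal bound; see also Yang \cite{Y}. These recent upper bounds depend only on the orders of the graphs, so for a sparse graph $H$ they are very far from $R(H)$.

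Here we compare the two numbers graph by graph. A graph is {\it $d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors, and the least such $d$ is its {\it degeneracy} $d(H)$. An $n$-vertex graph has $\log R(H)=\Omega(d(H)+\log n)$, and this is conjectured to be the right order \cite{CFS15}. For induced Ramsey numbers, Fox and Sudakov \cite{FS} proved
\begin{equation}\label{eq:FS}
\log\IR(H)=O\big(d(H)\cdot\log n\cdot\log\chi(H)\big).
\end{equation}
Thus the lower bound is the sum of the two parameters, while the upper bound involves their product. In general this gives only $\log \IR(H)\leq(\log R(H))^{2+o(1)}$. Our main result, Theorem \ref{general}, shows that the sum is essentially the truth.

We begin with a short lower bound. Let $S_m$ be obtained from $K_m$ by subdividing each edge once. This graph is $2$-degenerate, and its Ramsey number is linear in its order by a theorem of Alon \cite{A}.

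\begin{theorem}\label{lower}
For all sufficiently large $m$, $\IR(S_m)>\frac12\binom m2\ln m$. Hence $\IR(S_m)=\Omega(n\log n)$, where $n=|V(S_m)|$.
\end{theorem}

\begin{theorem}\label{general}
There is a constant $C$ such that, for every $d\geq 3$, any two $d$-degenerate graphs $H$ and $G$ on at most $n$ vertices satisfy
$$\log \IR(H,G)\leq (d+\log n)\exp\big(C\sqrt{\ln d\,\ln\ln d}\,\big).$$
Consequently, every graph $H$ on $n$ vertices satisfies
$$\log\IR(H)=\big(\log R(H)\big)^{1+o(1)}=\big(d(H)+\log n\big)^{1+o(1)},$$
where the $o(1)$ terms tend to zero as $n\to\infty$, uniformly in $H$.
\end{theorem}

The first bound improves on (\ref{eq:FS}) for all large $d$ up to any fixed power of $\log n$. For instance, when $d\leq \log n$ it gives $\IR(H)\leq n^{d^{o(1)}}$, whereas the exponent in (\ref{eq:FS}) is at least linear in $d$. When $d$ exceeds every fixed power of $\log n$, the second statement already follows from (\ref{eq:FS}).

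We do not prove that $\IR(H)\leq R(H)^{O(1)}$ for all $H$, and we leave this as a question. We do prove it for the hypercube $Q_d$, for which (\ref{eq:FS}) gives $2^{O(d^2)}$.

\begin{theorem}\label{cube}
There is a constant $C$ such that $\IR(Q_d)\leq 2^{Cd}$ for all $d\geq1$.
\end{theorem}

The factor $d\log n$ in (\ref{eq:FS}) comes from using a pseudorandom host. Our host depends on $H$. Its building block is an almost complete graph that carries a random placement of $H$ in which each edge of $H$ lands on an almost uniform pair of vertices, while no non-edge of $H$ ever lands on an edge. We obtain such graphs from families of sets whose difference sets are larger for edges than for non-edges. For Theorem \ref{general} these sets come from a cryptographic protocol of Liu, Vaikuntanathan and Wee \cite{LVW}.

Section \ref{Basic} recalls known results and develops the general construction. Section \ref{Proofs} contains the proofs of the three theorems.

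\section{Known results and general bounds}\label{Basic}

\subsection{$\IR(H)$ and $R(H)$ for sparse graphs}

Graphs of bounded degeneracy have linear Ramsey numbers by a theorem of Lee \cite{L}, and a linear bound for the hypercube was announced in \cite{O}. For maximum degree $\Delta$, \L uczak and R\"odl \cite{LR} showed that $\IR(H)$ is polynomial in $n$, and Conlon, Fox and Zhao \cite{CFZ} obtained $\IR(H)=O_\Delta(n^{2\Delta+8})$. If the treewidth is bounded as well, then $\IR(H)$ is linear, as shown by Hunter and Sudakov \cite{HS}. Fox and Sudakov \cite{FS} found trees with superlinear induced Ramsey number. Before Theorem \ref{lower}, the strongest lower bound known to us for bounded degeneracy was $ne^{c\log^*n}$; see the discussion in \cite{AG}. We include the following standard bound for completeness.

\begin{lemma}\label{Rlower}
Every graph $H$ on $n$ vertices has $\log R(H)\geq \frac13(d(H)+\log n-1)$.
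\end{lemma}

\begin{proof}
Let $d=d(H)$. Since $R(H)\geq n$, it suffices to show $R(H)\geq 2^{(d-1)/2}$, and we may assume $d\geq1$. The graph $H$ has a subgraph with $p\geq 2$ vertices and minimum degree $d$. If $N\leq 2^{(d-1)/2}$, then in a random coloring of $K_N$ the expected number of monochromatic copies of this subgraph is less than $N^p2^{1-dp/2}\leq 1$.
\end{proof}

\subsection{Tools}

We use Hoeffding's inequality: a sum of $m$ independent $[0,1]$-valued random variables exceeds its mean by $s$ or more with probability at most $e^{-2s^2/m}$, and the same holds for the lower tail. The only other result that our proofs take from the literature is the following theorem of Grolmusz \cite{Gr}; see \cite{DG} for this formulation.

\begin{theorem}[Grolmusz]\label{MV}
There is a constant $C_0$ such that for every $q\geq3$ there are $\ell'\leq\exp(C_0\sqrt{\ln q\,\ln\ln q})$ and vectors $a_i',b_i'\in\mathbb Z^{\ell'}$, $i\in[q]$, such that modulo $6$ we have $\langle a_i',b_i'\rangle= 0$, and $\langle a_i',b_j'\rangle\in\{1,3,4\}$ for $i\neq j$.
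\end{theorem}

For a measure $\nu$ and a function $f$ on a finite set we write $\nu(f)=\sum_x\nu(x)f(x)$. A probability measure $\xi$ on a finite abelian group is {\it $\eta$-biased} if $|\xi(\chi)|\leq\eta$ for every nontrivial character $\chi$. The next lemma is well known; compare Alon and Roichman \cite{AR}.

\begin{lemma}\label{bias}
For every finite abelian group $V$ and every $0<\eta\leq1$ there is an $\eta$-biased measure on $V$ whose support has size at most $5\eta^{-2}\ln(4|V|)$.
\end{lemma}

\begin{proof}
Let $\xi$ be the empirical measure of $T=\lceil4\eta^{-2}\ln(4|V|)\rceil$ independent uniform elements. For nontrivial $\chi$, each of the real and imaginary parts of $\xi(\chi)$ exceeds $\eta/\sqrt2$ in absolute value with probability at most $2e^{-T\eta^2/4}$. The sum of all these probabilities is less than $1$.
\end{proof}

\subsection{A general construction}

In this subsection $H$ is a graph on $n$ vertices. The first definition describes the input of the construction, and the second its output.

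\begin{definition*}
Let $K$ be a finite direct product of finite fields, each with at least $n$ elements. A {\it gap system for $H$ over $K$ with gap $s$} is a family of independent $K$-valued random variables $X_v,Y_v$, $v\in V(H)$, with the following properties. For all distinct $u,w$, the difference $X_u-Y_w$ is uniformly distributed on some set $S_{uw}\subseteq K$. Moreover, for some $0<\alpha\leq1$,
$$\frac{|S_{uw}||S_{wu}|}{|K|^2}\ \begin{cases}\geq\alpha&\text{if }uw\in E(H),\\ \leq 2^{-s}\alpha&\text{if }uw\notin E(H).\end{cases}$$
\end{definition*}

\begin{definition*}
Let $V$ be a finite set with uniform probability measure $\mu$. A {\it $\lambda$-frame for $H$} consists of a graph $\Gamma$ on $V$, a probability measure $\nu_z$ on $V$ for each $z\in V$, and a random map $\psi:V(H)\to V$, such that the following hold.
\begin{itemize}
\item[(F1)] At most $\lambda|V|^2$ ordered pairs in $V^2$ are not edges of $\Gamma$.
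\item[(F2)] If $u,w$ are distinct and non-adjacent in $H$, then for every outcome of $\psi$ no edge of $\Gamma$ joins $\supp\nu_{\psi(u)}$ to $\supp\nu_{\psi(w)}$.
\item[(F3)] Each $\psi(v)$ is uniform on $V$. If $uw\in E(H)$, then $(\psi(u),\psi(w))$ is within total variation distance $\lambda$ of uniform on $V^2$.
\item[(F4)] We have $\nu_z(x)\leq2\lambda$ for all $z,x$, and $\E_{z\sim\mu}|\nu_z(f)-\mu(f)|\leq\lambda$ for every $f:V\to[0,1]$.
\end{itemize}
\end{definition*}

For a matching $H$, frames are close relatives of the nearly complete graphs with large induced matchings of Alon, Moitra and Sudakov \cite{AMS}. The first step of the next proof adapts the key distribution scheme of Blom \cite{B}.

\begin{lemma}\label{frame}
Let $t\geq\max\{11,\log n\}$. If $H$ has a gap system over $K$ with gap $14t$, and $t\leq\log|K|\leq2^{t-2}$, then $H$ has a $2^{-t}$-frame on $|K|^4$ vertices.
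\end{lemma}

\begin{proof}
Let $\lambda=2^{-t}$ and $V=K^2\times K^2$. The assumptions give $n\leq1/\lambda$, $\ln(4|V|)\leq1/\lambda$ and $1/|V|\leq\lambda/2$.

Choose elements $\omega_v\in K$, $v\in V(H)$, whose pairwise differences are units. Let $\theta_0,\theta_1,\theta_2$ be uniform in $K^2$, independent of each other and of the gap system. Define $\phi(v)=(\phi_0(v),\phi_1(v))\in V$ by
$$\phi_0(v)=\theta_0+\omega_v\theta_1+(X_v+Y_v,\ \omega_vX_v),\qquad \phi_1(v)=\theta_1+\omega_v\theta_2+(0,\ Y_v).$$
Each $\phi(v)$ is uniform on $V$. For distinct $u,w$, consider the surjective homomorphism $L:V^2\to K^2$ given by
$$L\big((x_0,x_1),(y_0,y_1)\big)=(x_0+\omega_wx_1)-(y_0+\omega_uy_1).$$
Direct substitution gives
\begin{equation}\label{eq:L}
L(\phi(u),\phi(w))=(X_u-Y_w)\,(1,\omega_u)-(X_w-Y_u)\,(1,\omega_w).
\end{equation}
The map
$$(\theta_0,\theta_1,\theta_2)\mapsto\big((\theta_0+\omega_u\theta_1,\theta_1+\omega_u\theta_2),(\theta_0+\omega_w\theta_1,\theta_1+\omega_w\theta_2)\big)$$
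is injective and takes values in $\ker L$. As $|\ker L|=|K|^6$, it is a bijection onto $\ker L$. So, given all $X_v$ and $Y_v$, the pair $(\phi(u),\phi(w))$ is uniform on the fiber of $L$ specified by (\ref{eq:L}). The vectors $(1,\omega_u)$ and $(1,\omega_w)$ form a basis of $K^2$, and the two differences in (\ref{eq:L}) are independent. It follows that $(\phi(u),\phi(w))$ is uniform on a set $P_{uw}\subseteq V^2$ of density $|S_{uw}||S_{wu}|/|K|^2$.

Next we add noise, enough to remove the correlation on edges but not on non-edges. Let $\eta=\lambda^{1/2}\alpha^{1/4}$, and take from Lemma \ref{bias} an $\eta$-biased measure $\xi$ and a $\lambda$-biased measure $\xi'$ on $V$. Put $\psi(v)=\phi(v)+Z_v$, where the $Z_v$ are new independent samples from $\xi$. Let $\nu_z$ be the translate of $\xi'$ by $z$. Set
$$\Xi=\supp\xi+\supp\xi',\qquad Q=\bigcup_{u\neq w,\ uw\notin E(H)}\big(P_{uw}+(\Xi\times\Xi)\big),$$
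where the union is over ordered pairs. The relation $Q$ is symmetric. Join distinct $x,y\in V$ in $\Gamma$ if $(x,y)\notin Q$. Then (F2) holds by construction.

We have $|\Xi|^2\leq625\,\eta^{-4}\lambda^{-4}\ln^4(4|V|)\leq625\,\alpha^{-1}\lambda^{-10}$. Hence the density of $Q$ in $V^2$ is at most
$$n^2\cdot\lambda^{14}\alpha\cdot625\,\alpha^{-1}\lambda^{-10}\leq625\lambda^2\leq\lambda/2.$$
The diagonal has density at most $\lambda/2$, so (F1) holds.

For (F3), each $\psi(v)$ is clearly uniform. Let $uw\in E(H)$, and let $g$ and $g'$ be the densities of $(\phi(u),\phi(w))$ and $(\psi(u),\psi(w))$ with respect to $\mu\times\mu$. Then $\|g\|_2^2\leq1/\alpha$. Both marginals of $g$ are uniform, so its Fourier coefficient at $(\chi,\chi')$ vanishes if exactly one of $\chi,\chi'$ is trivial. If both are nontrivial, the noise multiplies this coefficient by a number of modulus at most $\eta^2$. By Parseval's identity, $\|g'-1\|_1\leq\|g'-1\|_2\leq\eta^2\alpha^{-1/2}=\lambda$.

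Finally, Fourier inversion gives $\xi'(x)\leq1/|V|+\lambda\leq2\lambda$, and Parseval's identity gives $\E_z(\nu_z(f)-\mu(f))^2\leq\lambda^2\mu(f^2)\leq\lambda^2$. This proves (F4).
\end{proof}

We now show that a frame turns the usual common neighborhood condition for embedding a degenerate graph into a condition for embedding it as an induced subgraph. Fix an ordering of $V(H)$, and let $N^-(w)$ be the set of earlier neighbors of $w$. The embedding is random and greedy, as in \cite{L}. The difficulty is that (F3) controls only pairs, while a vertex has up to $d$ earlier neighbors. We overcome this with a second moment argument.

\begin{lemma}\label{embed}
Let $d\geq1$, suppose that $|N^-(w)|\leq d$ for all $w$, and fix a $\lambda$-frame for $H$. Let $W_v\subseteq V$ and $0<\beta_v\leq1$ be given for $v\in V(H)$, with $\mu(W_v)\geq\epsilon>0$. Let $E_{uw}\subseteq V^2$ be given for $u\in N^-(w)$. Suppose that for every $w$ and every choice of $x_u\in W_u$, $u\in N^-(w)$, at least $\beta_w|W_w|$ elements $y\in W_w$ satisfy $(x_u,y)\in E_{uw}$ for all $u\in N^-(w)$. Suppose also that
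$$\lambda\leq\frac{\epsilon\beta}{200nd},\qquad\text{where}\quad\beta=\min_w\ \beta_w^2\prod_{u\in N^-(w)}\frac{\beta_u}4.$$
Then there are distinct $x_v\in W_v$, $v\in V(H)$, such that $(x_u,x_w)\in E_{uw}$ whenever $u\in N^-(w)$, and $x_ux_w\notin E(\Gamma)$ whenever $uw\notin E(H)$.
\end{lemma}

\begin{proof}
Let $\mu_v$ be the uniform measure on $W_v$. Let $\rho_v$ be $\nu_{\psi(v)}$ conditioned on $W_v$, with $\rho_v=\mu_v$ if $\nu_{\psi(v)}(W_v)=0$. Thus $\rho_v$ depends only on $\psi(v)$. For $f:V\to[0,1]$, writing $\nu=\nu_{\psi(v)}$ and $W=W_v$, we have
$$|\rho_v(f)-\mu_v(f)|\leq\frac{|\nu(f1_W)-\mu(f1_W)|+|\nu(W)-\mu(W)|}{\mu(W)}.$$
So by (F3) and (F4), for every fixed $f$,
\begin{equation}\label{eq:sample}
\E_\psi|\rho_v(f)-\mu_v(f)|\leq2\lambda/\epsilon.
\end{equation}

Fix $w$; below, $u$ ranges over $N^-(w)$. For a tuple $x=(x_u)_u$, let $f_x(y)$ be the indicator that $(x_u,y)\in E_{uw}$ for all $u$. Put $\sigma=\rho_w-\mu_w$ and
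$$\Delta_w=\E_{x\sim\prod_u\rho_u}\ \sigma(f_x)^2,\qquad\Delta_w'=\E_{x\sim\prod_u\mu_u}\ \sigma(f_x)^2.$$
Since $|\sigma(f_x)|\leq1$, inequality (\ref{eq:sample}) gives $\E_\psi\Delta_w'\leq2\lambda/\epsilon$. Let $g_{u,y,y'}$ be the indicator of the set of $z$ with $(z,y),(z,y')\in E_{uw}$. Expanding the square gives
$$\Delta_w=\sum_{y,y'}\sigma(y)\sigma(y')\prod_u\rho_u(g_{u,y,y'}),$$
and the same formula holds for $\Delta_w'$ with $\mu_u$ in place of $\rho_u$. All factors of these products lie in $[0,1]$, so
$$|\Delta_w-\Delta_w'|\leq\sum_u\Big(\sum_{y,y'}|\sigma(y)||\sigma(y')|\,\big|\rho_u(g_{u,y,y'})-\mu_u(g_{u,y,y'})\big|\Big).$$
The expression in parentheses lies in $[0,4]$ and depends only on $(\psi(u),\psi(w))$. If this pair were uniform on $V^2$, then by (\ref{eq:sample}) the expectation of the expression would be at most $8\lambda/\epsilon$. By (F3), its true expectation is at most $8\lambda/\epsilon+4\lambda$. Therefore
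$$\E_\psi\Delta_w\leq14d\lambda/\epsilon.$$

By Markov's inequality, $\sum_w\Delta_w>42nd\lambda/\epsilon$ has probability at most $1/3$. By (F4), the probability that $\nu_{\psi(v)}(W_v)<\epsilon/2$ for some $v$ is at most $2n\lambda/\epsilon<1/3$. Fix an outcome of $\psi$ for which neither event occurs. Then $\supp\rho_v\subseteq W_v\cap\supp\nu_{\psi(v)}$, and $\rho_v(y)\leq4\lambda/\epsilon$ for all $y$.

We choose the vertices $x_w$ in order. At step $w$, let $x=(x_u)_{u\in N^-(w)}$, and let $C_w$ be the set of unused $y\in W_w$ with $f_x(y)=1$. If $\rho_w(C_w)<\beta_w/4$, the process fails. Otherwise we sample $x_w$ from $\rho_w$ conditioned on $C_w$. If the process never fails, then by (F2) the chosen vertices are as required.

The used vertices have $\rho_w$-measure at most $4n\lambda/\epsilon\leq\beta_w/4$. So failure at step $w$ implies $\rho_w(f_x)<\beta_w/2$, while $\mu_w(f_x)\geq\beta_w$ by assumption. The tuples $x$ with this property have measure at most $4\Delta_w/\beta_w^2$ under $\prod_u\rho_u$. Whatever the history, step $u$ selects a given vertex $y$ with probability at most $4\rho_u(y)/\beta_u$. Hence the process reaches step $w$ with a given tuple $x$ with probability at most $\prod_u4\rho_u(x_u)/\beta_u$. The total probability of failure is thus at most
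$$\sum_w\frac{4\Delta_w}{\beta}\leq\frac{168nd\lambda}{\epsilon\beta}<1.\qedhere$$
\end{proof}

For Theorem \ref{general} we need the following special case.

\begin{lemma}\label{dense}
Let $d\geq1$, let $H$ be $d$-degenerate with a proper coloring $c:V(H)\to[k]$, and fix a $\lambda$-frame for $H$. Let $W_1,\ldots,W_k\subseteq V$, not necessarily disjoint, satisfy $\mu(W_i)\geq\epsilon>0$. For $i\neq j$, let $E_{ij}\subseteq W_i\times W_j$ have density at least $1-\frac1{8kd}$, with $E_{ji}$ the transpose of $E_{ij}$. If $\lambda\leq\epsilon8^{-d}/(1600nd)$, then there are distinct $x_v\in W_{c(v)}$ such that $(x_u,x_w)\in E_{c(u)c(w)}$ for $uw\in E(H)$, and $x_ux_w\notin E(\Gamma)$ for $uw\notin E(H)$.
\end{lemma}

\begin{proof}
Delete from $W_i$ each element that, for some $j\neq i$, is unrelated in $E_{ij}$ to more than $|W_j|/(4d)$ elements of $W_j$. Each $j$ accounts for at most $|W_i|/(2k)$ deletions, so the remaining set $W_i'$ has size at least $|W_i|/2$. Any $d$ or fewer remaining elements, taken from parts with indices other than $j$, are jointly related to all but at most $|W_j|/4\leq|W_j'|/2$ elements of $W_j'$. Apply Lemma \ref{embed} to the sets $W'_{c(v)}$, with $\epsilon/2$ in place of $\epsilon$ and with all $\beta_v=1/2$. Here $\beta\geq8^{-d}/4$.
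\end{proof}

\section{Proofs of the main results}\label{Proofs}

\subsection{Proof of Theorem \ref{lower}}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $p=\binom m2$, and let $F$ be a graph on $N\leq\frac12p\ln m$ vertices. Color its edges red or blue uniformly and independently.

Fix a set $A$ of $m$ vertices. For each pair $D\subseteq A$, let $Y_D$ be the set of vertices outside $A$ whose neighborhood in $A$ is exactly $D$. These sets are disjoint, so at least $p/2$ of them have size at most $\ln m$. If $A$ is the set of branch vertices of a red induced copy of $S_m$, then every $Y_D$ contains a vertex with two red edges to $D$. These events are independent for different $D$. If $|Y_D|\leq\ln m$, the event for $D$ fails with probability $(3/4)^{|Y_D|}\geq m^{-1/3}$.

The same applies to blue. So a monochromatic induced copy of $S_m$ exists with probability at most $2N^m\exp(-pm^{-1/3}/2)$, which is less than $1$ for large $m$.
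\end{proof}

\subsection{Proof of Theorem \ref{general}}

We first construct a gap system for an arbitrary degenerate graph. The next lemma restates in additive terms the protocol of Liu, Vaikuntanathan and Wee \cite{LVW} for conditional disclosure of secrets, which builds on work of Dvir and Gopi \cite{DG}. We follow the simplified version in \cite{ABL}.

\begin{lemma}\label{index}
Let $q\geq3$, and let $\ell=\ell'+1$ with $\ell'$ as in Theorem \ref{MV}. There are independent random elements $X^i$, $i\in[q]$, and $Y^D$, $D\subseteq[q]$, of $\F_2^\ell\times\F_3^\ell$ such that $X^i-Y^D$ is uniform on a set of density $2/3$ if $i\in D$, and on a set of density $1/3$ if $i\notin D$.
\end{lemma}

\begin{proof}
Put $a_i=(1,-a_i')$ and $b_j=(1,b_j')$. Then $\langle a_i,b_i\rangle\equiv1\pmod6$, and for $i\neq j$ the integer $\langle a_i,b_j\rangle$ is divisible by $2$ or by $3$. Below we reduce these vectors modulo $2$ or $3$ as appropriate. Define $g_D:\F_2^\ell\to\F_3^\ell$ by
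$$g_D(x)=\sum_{j\in D}(-1)^{\langle x,b_j\rangle}b_j.$$
Let $Y^D=(x,g_D(x))$, with $x$ uniform in $\F_2^\ell$. Let $X^i=(e\,a_i,y)$, where $e$ is uniform in $\{0,1\}$ and $y$ is independent and uniform in the hyperplane $\{y\in\F_3^\ell:\langle a_i,y\rangle=0\}$.

Put $x'=x+ea_i$. Then $x'$, $e$ and $y$ are independent, $x'$ is uniform, and
$$Y^D-X^i=\big(x',\ g_D(x'+ea_i)-y\big).$$
Given $x'$ and $e$, the second coordinate is uniform on the affine hyperplane on which $\langle a_i,\cdot\rangle$ equals $\langle a_i,g_D(x'+ea_i)\rangle$. In $\F_3$ we have
$$\langle a_i,\ g_D(x'+a_i)-g_D(x')\rangle=\sum_{j\in D}(-1)^{\langle x',b_j\rangle}\big((-1)^{\langle a_i,b_j\rangle}-1\big)\langle a_i,b_j\rangle.$$
Every term with $j\neq i$ vanishes, and the term with $j=i$ is nonzero. So, for every $x'$, the hyperplanes for $e=0$ and $e=1$ coincide if $i\notin D$ and are disjoint if $i\in D$.
\end{proof}

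\begin{lemma}\label{gap}
Let $H$ be a $d$-degenerate graph on $n$ vertices, $d\geq3$, and let $s\geq14\log n$ be a positive integer. Then $H$ has a gap system with gap $s$ over a ring $K$ with $|K|=6^{5s\ell}$, where $\ell=\exp(O(\sqrt{\ln d\,\ln\ln d}))$.
\end{lemma}

\begin{proof}
Order $V(H)$ so that $|N^-(w)|\leq d$ for all $w$. Let $q=5d$ and $m=5s$, and take $\ell$ from Lemma \ref{index}. Choose maps $\pi_1,\ldots,\pi_m:V(H)\to[q]$ uniformly and independently. For distinct $u,w$, let
$$z(u,w)=\big|\{r\in[m]:\pi_r(u)\notin\pi_r(N^-(w))\}\big|.$$
If $u\in N^-(w)$, then $z(u,w)=0$. Otherwise each $r$ is counted independently with probability at least $4/5$, so $z(u,w)<3s$ has probability at most $e^{-2s/5}<n^{-2}$. Fix the maps so that $z(u,w)\geq3s$ whenever $u\notin N^-(w)$.

Let $K=\F_{2^{\ell m}}\times\F_{3^{\ell m}}$, and identify its additive group with $(\F_2^\ell\times\F_3^\ell)^m$. Both fields have at least $n$ elements. Let the $r$-th coordinate of $X_v$ be a copy of $X^{\pi_r(v)}$, and let the $r$-th coordinate of $Y_v$ be a copy of $Y^{\pi_r(N^-(v))}$, all copies being independent. By Lemma \ref{index}, $X_u-Y_w$ is uniform on a set of density $(2/3)^m2^{-z(u,w)}$.

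If $uw$ is an edge, then one of $z(u,w)$, $z(w,u)$ is zero, so their sum is at most $5s$. If $uw$ is not an edge, their sum is at least $6s$. Thus we have a gap system with $\alpha=(2/3)^{2m}2^{-5s}$.
\end{proof}

The host graph will be a product of about $\log d$ copies of a frame. We analyze a coloring by the method of Graham, R\"odl and Ruci\'nski \cite{GRR}, which was applied to induced copies of degenerate graphs in \cite{FS}: either a greedy embedding succeeds in blue, or there are $d+1$ large sets with very few blue edges between them. The product structure supplies a fresh frame at each level of this recursion, so that the costs of the levels add up in the exponent.

\begin{proof}[Proof of Theorem \ref{general}]
Replacing $H$ and $G$ by their disjoint union, which at most doubles $n$, it suffices to bound $\IR(H)$ for a $d$-degenerate graph $H$ on $n$ vertices. Fix an ordering with $|N^-(w)|\leq d$ for all $w$. Let $h=\lceil\log(d+1)\rceil$ and $k=2^h$. Then $d+1\leq k\leq2d$, so $H$ has a proper coloring $c:V(H)\to[k]$. Put
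$$\delta=\frac1{16kd},\qquad\tau=\frac\delta{2k},\qquad\gamma=\frac{\tau^d}n,\qquad\epsilon_j=\Big(\frac\gamma4\Big)^{h-j}\quad(0\leq j\leq h),$$
and let $\epsilon=\epsilon_0$. Note that $\log(1/\epsilon)=O((d+\log n)\log^2d)$. Let $t=\lceil C_1(d+\log n)\log^2d\rceil$ and $\lambda=2^{-t}$, where the absolute constant $C_1$ is large enough that
\begin{equation}\label{eq:lambda}
\lambda\leq\epsilon^2\delta\qquad\text{and}\qquad\lambda\leq\frac{\epsilon\,8^{-d}}{1600nd}.
\end{equation}
Apply Lemma \ref{gap} with $s=14t$. Since $\ell=O(d)=O(t)$, for large $C_1$ the resulting ring satisfies $t\leq\log|K|\leq2^{t-2}$. By Lemma \ref{frame}, $H$ has a $\lambda$-frame whose graph $\Gamma$ has vertex set $V$ with $\log|V|=O(t\ell)$.

By (F1) and (\ref{eq:lambda}), if $W,W'\subseteq V$ have density at least $\epsilon$, then at most $\delta|W||W'|$ pairs in $W\times W'$ are not edges of $\Gamma$. Applying Lemma \ref{dense} with $W_1=\cdots=W_k=W$, and with each $E_{ij}$ the adjacency relation of $\Gamma$ on $W$, we obtain:
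\begin{equation}\label{eq:vertex}
\text{every $W\subseteq V$ with $\mu(W)\geq\epsilon$ contains an induced copy of $H$ in $\Gamma$.}
\end{equation}

Let $F$ be the graph on $V^{h+1}$ in which $x=(x_h,\ldots,x_0)$ and $y=(y_h,\ldots,y_0)$ are adjacent if and only if
\begin{itemize}
\item[(a)] $x_i\neq y_i$ for some $i\geq1$, and $x_iy_i\in E(\Gamma)$ for the largest such $i$; and
\item[(b)] $x_0y_0\in E(\Gamma)$.
\end{itemize}
A {\it $j$-box} is the set of all vertices with prescribed coordinates $x_h,\ldots,x_{j+1}$. Thus $V(F)$ is the only $h$-box, and for $j\geq1$ each $j$-box splits into $(j-1)$-boxes indexed by the value of $x_j$. Two $0$-boxes are {\it linked} if their vertices satisfy (a).

Consider a red/blue coloring of $F$ with no blue induced copy of $H$.

\begin{claim*}
Let $0\leq j\leq h$, and let $U$ be a subset of a $j$-box with density at least $\epsilon_j$. Then $U$ contains $2^j$ sets that lie in pairwise linked $0$-boxes and have density at least $\epsilon$ in their $0$-boxes, such that any two of these sets, $W$ and $W'$, are joined by at most $\delta|W||W'|$ blue edges.
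\end{claim*}

We use induction on $j$. For $j=0$, take $U$ itself. Let $j\geq1$. The values $z\in V$ such that $U$ has density at least $\epsilon_j/2$ in the $(j-1)$-box indexed by $z$ form a set of density at least $\epsilon_j/2\geq\epsilon$. By (\ref{eq:vertex}), this set contains an induced copy $(z_v)_{v\in V(H)}$ of $H$ in $\Gamma$. Let $U_v$ be the part of $U$ in the $(j-1)$-box indexed by $z_v$. By (a), $F$ has no edges between $U_u$ and $U_w$ if $uw\notin E(H)$. So there is no blue copy of $H$ that places each $v$ in $U_v$, since such a copy would be induced.

We deduce that there are an edge $uw$ of $H$ and sets $A\subseteq U_u$, $B\subseteq U_w$, with $|A|\geq\gamma|U_u|$ and $|B|\geq\gamma|U_w|$, such that every vertex of $A$ has fewer than $\tau|B|$ blue neighbors in $B$. Suppose not, and embed $H$ in order. For each unembedded $w$, let $C_w\subseteq U_w$ be the common blue neighborhood of the images of its embedded neighbors. We maintain $|C_w|\geq\tau^r|U_w|$, where $r\leq d$ is the number of these neighbors. In particular $|C_w|\geq n\gamma|U_w|$ at all times. When we embed $u$, for each later neighbor $w$ there are fewer than $\gamma|U_u|$ vertices of $C_u$ with fewer than $\tau|C_w|$ blue neighbors in $C_w$. As $|C_u|\geq n\gamma|U_u|$, some vertex of $C_u$ is suitable for all these $w$. The embedding can therefore be completed, a contradiction.

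The set $A$ has density at least $\gamma\epsilon_j/2\geq\epsilon_{j-1}$ in its $(j-1)$-box. By induction it contains suitable sets $W_1,\ldots,W_{2^{j-1}}$. For each $i$ there are fewer than $\tau|W_i||B|$ blue edges between $W_i$ and $B$. Hence at most $(\tau/\delta)|B|=|B|/(2k)$ vertices of $B$ have more than $\delta|W_i|$ blue neighbors in $W_i$. Delete these vertices from $B$ for every $i$. The remaining set $B'$ has size at least $|B|/2$, and so has density at least $\gamma\epsilon_j/4=\epsilon_{j-1}$ in its $(j-1)$-box. By induction, $B'$ contains another $2^{j-1}$ suitable sets.

By the choice of $B'$, the blue density between a set found in $A$ and a set found in $B'$ is at most $\delta$. Their $0$-boxes are linked because $z_uz_w\in E(\Gamma)$. This proves the claim.

\medskip
Apply the claim with $j=h$ and $U=V(F)$ to obtain sets $W_1,\ldots,W_k$. Identify each $W_i$ with a subset of $V$ through the coordinate $x_0$. For $i\neq j$ the two $0$-boxes are linked, so a pair in $W_i\times W_j$ is an edge of $F$ exactly when it is an edge of $\Gamma$. At most a $\delta$-fraction of these pairs are non-edges, and at most a $\delta$-fraction are blue. Hence the set $E_{ij}$ of red pairs has density at least $1-2\delta=1-\frac1{8kd}$. By (\ref{eq:lambda}), Lemma \ref{dense} applies and gives a red copy of $H$ in $F$. This copy is induced by (b).

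Thus $F\ind(H,H)$, and
$$\log\IR(H)\leq(h+1)\log|V|=O\big((d+\log n)\,\ell\log^3d\big).$$
Since $\ell=\exp(O(\sqrt{\ln d\,\ln\ln d}))$ and $d\geq3$, this is the first assertion of the theorem.

For the second assertion, let $M=d(H)+\log n$. Lemma \ref{Rlower} and the first assertion, used with $d=\max\{d(H),3\}$, give
$$\frac{M-1}3\leq\log R(H)\leq\log\IR(H)\leq(M+3)\exp\Big(C\sqrt{\ln(M+3)\ln\ln(M+3)}\Big).$$
Both outer expressions are $M^{1+o(1)}$, and $M\geq\log n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{cube}}

For the hypercube there is a gap system with $\log|K|$ proportional to the gap. It uses the random parities of Kushilevitz, Ostrovsky and Rabani \cite{KOR}.

\begin{lemma}\label{cubegap}
For every integer $s\geq24d$, the graph $Q_d$ has a gap system with gap $s$ over the field with $2^{24s}$ elements.
\end{lemma}

\begin{proof}
Let $m=24s$ and $V(Q_d)=\F_2^d$. Choose $g_1,\ldots,g_m\in\F_2^d$ with all coordinates independent and equal to $1$ with probability $1/4$. Let $T_v=\{r\in[m]:\langle g_r,v\rangle=1\}$. If $u$ and $w$ have Hamming distance $j$, then $|T_u\triangle T_w|$ is binomial with mean $m(1-2^{-j})/2$. This mean is $6s$ for $j=1$ and at least $9s$ for $j\geq2$. Since $4^de^{-s/12}<1$, Hoeffding's inequality allows us to fix the vectors so that $|T_u\triangle T_w|\leq7s$ for all edges and $|T_u\triangle T_w|\geq8s$ for all non-edges.

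Identify the additive group of the field with $\F_2^m$. Let $X_v$ be uniform among the vectors supported in $T_v$, and $Y_v$ uniform among those supported in $[m]\setminus T_v$, all independently. Then $X_u-Y_w$ is uniform among the vectors that vanish on $T_w\setminus T_u$. So $|S_{uw}||S_{wu}|/|K|^2=2^{-|T_u\triangle T_w|}$, and we may take $\alpha=2^{-7s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
Let $t=20000d$ and $\lambda=2^{-t}$. By Lemma \ref{cubegap} with $s=14t$ and Lemma \ref{frame}, $Q_d$ has a $\lambda$-frame whose graph $\Gamma$ has $N=2^{1344t}$ vertices. We show that $\Gamma\ind(Q_d,Q_d)$.

Color the edges of $\Gamma$. By (F1), one color, say red, has average degree at least $N/3$. We use dependent random choice \cite{FS2}. Let $p=5376d$ and $\beta_0=2^{-t/4}$, and let $U$ be the common red neighborhood of $p$ independent uniform vertices. By convexity, $\E|U|\geq3^{-p}N$. Call a $d$-tuple of vertices {\it bad} if it has fewer than $\beta_0N$ common red neighbors. The expected number of bad tuples in $U^d$ is at most $N^d\beta_0^p=1$. Choosing a suitable outcome and deleting one vertex from each bad tuple, we obtain a set $U'$ with no bad tuple and with $\mu(U')\geq\epsilon:=3^{-p}/2$.

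Order $V(Q_d)$ with the vertices of even weight first. For even $v$, let $W_v=U'$ and $\beta_v=1$. For odd $v$, let $W_v=V$ and $\beta_v=\beta_0$. Let each $E_{uw}$ be the red adjacency relation. In the notation of Lemma \ref{embed} we have $\beta=2^{-t/2}4^{-d}$. The condition $\lambda\leq\epsilon\beta/(200\cdot2^dd)$ reads
$$2^{10000d}\geq400d\cdot8^d\cdot3^{5376d},$$
which holds for all $d\geq1$. So Lemma \ref{embed} gives a red induced copy of $Q_d$.
\end{proof}

\end{document}
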